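\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathsf G}
\newcommand{\LL}{\mathsf L}
\newcommand{\Par}{\mathsf P}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\II}{\mathbf I}
\newcommand{\PP}{\mathbf P}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bord}{\partial\Gamma}
\DeclareMathOperator{\Hff}{Hff}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\PGL}{\mathsf{PGL}}
\DeclareMathOperator{\PSL}{\mathsf{PSL}}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
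\newtheorem{corA}{Corollary}
\renewcommand{\thecorA}{\Alph{corA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}

\title{Hessian and minima of Hausdorff dimension without hyperconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bridgeman, Pozzetti, Sambarino and Wienhard identified the Hessian of the Hausdorff dimension on purely imaginary directions with a pressure form, at real $(1,1,2)$-hyperconvex representations. We extend their formula to every Zariski-dense $\Theta$-positive representation and every root in $\Theta$, in particular to Zariski-dense maximal representations. For this we construct the pressure form and show that it is positive definite. We also prove Bowen's rigidity theorem for every irreducible projective Anosov representation of a surface group into $\PGL_d(\C)$: if the limit curve has dimension one, then it is Lipschitz and the representation is real.
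\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quasi-Fuchsian surface group preserves a Jordan curve in the Riemann sphere, and two classical theorems describe the minimum of the Hausdorff dimension of this curve. Bowen \cite{Bow} showed that the dimension is one only for Fuchsian groups. Bridgeman--Taylor \cite{BT} and McMullen \cite{McM} showed that its Hessian in the directions normal to Teichm\"uller space recovers the Weil--Petersson metric.

Both questions make sense for Anosov representations. Throughout, $\Gamma$ is a word hyperbolic group whose boundary $\bord$ is a circle, and $\G$ is a connected semisimple real algebraic group of adjoint type. If $\Theta$ is a set of simple restricted roots and $\alpha\in\Theta$, a $\Theta$-Anosov representation $\rho$ into $\G_\R$ or $\G_\C$ has a limit curve $\xi^\alpha_\rho(\bord)$ in the flag manifold associated to $\alpha$. We write $\Hff_\alpha(\rho)\geq1$ for its Hausdorff dimension with respect to a Riemannian metric, and $J$ for the complex structure of the $\G_\C$-character variety.

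\begin{thm}[Bridgeman--Pozzetti--Sambarino--Wienhard {\cite[Theorem A]{BPSW}}]\label{t.bpsw}
Let $\rho:\Gamma\to\PSL_d(\R)$ be $(1,1,2)$-hyperconvex and a regular point of the character variety. Then $\Hess\Hff_{\alpha_1}(Jv)=\PP^{\alpha_1}(v)$ for every real tangent vector $v$, where $\PP^{\alpha_1}$ is the spectral gap pressure form.
\end{thm}

This covers Hitchin representations, and all but the last of the Anosov roots of $\Theta$-positive representations into $\mathsf{SO}(p,q)$. Sambarino \cite{Sam} later studied when these Hessians degenerate. He proved that they are positive at Zariski-dense Hitchin representations, with an analogue for positive representations.

Maximal representations are excluded from Theorem \ref{t.bpsw}, and \cite[\S2.3]{BPSW} names two obstacles. The root $\alpha$ is not given by a H\"older potential, so there is no evident pressure form. Moreover, the dimension of a complex deformation is not known to be a critical exponent. Our first result overcomes both difficulties at the level of the Hessian.

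We work with \emph{$\alpha$-monotone} representations (Definition \ref{d.mono}). These are the representations whose limit curve is mapped injectively by each member of a compact family of projections to the line. The family is parametrized by $\bord$ and by a closed orbit in $\P(E^*)$, where $E$ is the module of the Levi subgroup generated by the root space of $-\alpha$. Real hyperconvex representations are $\alpha_1$-monotone, with $\dim E=1$. Positive representations are $\alpha$-monotone for every $\alpha\in\Theta$.

The limit curve of a monotone representation $\rho$ is rectifiable. Let $\sigma$ be the Cartan projection. For a real deformation $\eta$ of $\rho$ we define the \emph{dynamical intersection}
\begin{equation}\label{e.defI}
\II^\alpha(\rho,\eta)=\lim_{n\to\infty}\frac{\alpha\big(\sigma(\eta(\gamma_n))\big)}{\alpha\big(\sigma(\rho(\gamma_n))\big)},
\end{equation}
where $(\gamma_n)$ is a geodesic ray in $\Gamma$ whose endpoint is typical for arc length on $\xi^\alpha_\rho(\bord)$. Section \ref{s.inter} shows that this is well defined.

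\begin{thmA}\label{tA}
Let $\rho:\Gamma\to\G_\R$ be $\Theta$-Anosov and $\alpha$-monotone. Assume that $\dim E=1$ or that $\rho$ is Zariski dense. Let $\rho_z:\Gamma\to\G_\C$, for $z$ near $0$ in $\C^D$, be a holomorphic family with $\rho_0=\rho$, taking values in $\G_\R$ when $z$ is real. Then there is a positive semidefinite quadratic form $\PP^\alpha$ on $\R^D$ such that
\begin{align*}
\II^\alpha(\rho,\rho_t)&=1+\tfrac12\PP^\alpha(t)+o(|t|^2)&&(t\in\R^D),\\
\Hff_\alpha(\rho_z)&=1+\tfrac12\PP^\alpha(\im z)+o(|z|^2)&&(z\in\C^D).
\end{align*}
If $\G$ is simple and $\rho$ is Zariski dense, then $\PP^\alpha(v)>0$ unless the cocycle $\partial_v\rho$ is a coboundary.
\end{thmA}

For hyperconvex $\rho$ this is the formula of Theorem \ref{t.bpsw}. In general we call $\PP^\alpha$ the \emph{pressure form}, and by a Hessian we mean the quadratic term of a second order Taylor expansion. Zariski-dense representations of a closed surface group $\pi_1S$ are smooth points of the character variety, so we obtain the following.

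\begin{corA}\label{cA}
Let $\G$ be simple with a $\Theta$-positive structure, and let $\rho:\pi_1S\to\G_\R$ be Zariski dense and $\Theta$-positive. For every $\alpha\in\Theta$ and every real tangent vector $v\neq0$ at $\rho$,
$$\Hess\Hff_\alpha(Jv)=\PP^\alpha(v)>0.$$
In particular this holds at every Zariski-dense maximal representation.
\end{corA}

The new cases are those with $\dim E>1$: Hermitian groups of tube type and higher rank, the last root for $\mathsf{SO}(p,q)$, and the corresponding root in the exceptional family.

\begin{obs}
Zariski density cannot be dropped when $\dim E>1$. Let $\eta_z$ be a holomorphic disc of quasi-Fuchsian representations into $\mathsf{SL}_2(\C)$, Fuchsian for real $z$, with non-zero derivative in Teichm\"uller space. Then $\eta_{z_1}\oplus\eta_{z_2}$ deforms a maximal representation into $\mathsf{Sp}_4(\R)$. By Kim--Minsky--Oh \cite{KMO}, its limit curve in $\C\P^1\times\C\P^1$ has dimension
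$$\max_i\Hff(\eta_{z_i})=1+c\max_i(\im z_i)^2+o(|z|^2),\qquad c>0.$$
This function has no Hessian at $0$.
\end{obs}

Our second result concerns the global minimum. The Hessian formula yields local versions of Bowen's theorem \cite{BPSW,Sam}. Farre--Pozzetti--Viaggi \cite{FPV} proved a global one: a \emph{fully hyperconvex} representation into $\PSL_d(\C)$ whose limit set in the full flag manifold has dimension one is real. Under a single hyperconvexity condition they showed that the corresponding eigenvalue ratios are real. More recently Yao \cite{Yao} proved that an irreducible Anosov surface group in $\PGL_3(\R)$ with a one-dimensional limit curve is Hitchin. We assume neither hyperconvexity nor a bound on $d$.

\begin{thmA}\label{tB}
Let $\rho:\Gamma\to\PGL_d(\C)$ be irreducible and projective Anosov. Its limit curve in $\P(\C^d)$ has Hausdorff dimension one if and only if it is a Lipschitz submanifold. In that case $\rho$ is conjugate into $\PGL_d(\R)$.
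\end{thmA}

Irreducibility is needed, as the sum of a Fuchsian representation and a non-real unitary character shows. Among irreducible representations with a second gap, the minima turn out to be exactly the real hyperconvex ones.

\begin{corA}\label{cB}
Let $d\geq3$ and let $\rho:\Gamma\to\PGL_d(\C)$ be irreducible and $\{\alpha_1,\alpha_2\}$-Anosov. Then $\Hff_{\alpha_1}(\rho)=1$ if and only if $\rho$ is conjugate to a real $(1,1,2)$-hyperconvex representation.
\end{corA}

One question from \cite[\S2.3]{BPSW} is only partly answered here. We show that $\Hff_\alpha(\rho_z)$ agrees with the critical exponent of $\alpha$ up to $o(|z|^2)$ (Remark \ref{r.exp}). We do not prove that they are equal, nor that $\Hff_\alpha$ is of class $C^2$. Exact dimension formulas without conformality are known for Anosov subgroups of $\mathsf{SL}_3(\R)$ \cite{LPX}, for the non-folding groups of \cite{Yao} (which include real positive representations), and for self-affine sets with Zariski-dense linear part in $\mathsf{GL}_d(\R)$ \cite{LPZ}. We use none of them.

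The proof of Theorem \ref{tA} replaces the thermodynamic formalism by a Markov chain on the space of projections. Chains of this type, weighted by matrix norms, appear in Guivarc'h--Le Page \cite{GL}. For positive representations our projections are closely related to the photon projections of \cite{BGLPW}. The main new estimate is that the chain contracts in $L^q$ for some $q>2$. Because of it, the scales at which a complex deformation loses monotonicity cost only $o(|z|^2)$ in dimension. The coding of the circle follows Bowen \cite{Bow}, and reading the Hessian as a variance follows McMullen \cite{McM}.

\subsection*{Outline of the paper}
Section \ref{s.anosov} recalls the background and turns limit curves into a family of self-affine curves. Section \ref{s.chain} introduces the Markov chain and proves the contraction estimate. In Section \ref{s.pressure} we construct the pressure form, relate it to $\II^\alpha$ and prove its non-degeneracy. Section \ref{s.A} completes the proof of Theorem \ref{tA}. Section \ref{s.B}, which depends only on Section \ref{s.anosov}, proves Theorem \ref{tB} and Corollary \ref{cB}.

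\section{Anosov representations}\label{s.anosov}

\subsection{Basic notions}
Let $\Delta$ be the set of simple restricted roots of $\G_\R$ and let $\Theta\subset\Delta$. Denote by $\Par_\Theta$ and $\check\Par_\Theta$ the associated opposite parabolic subgroups, by $\LL$ their intersection, and by $\check{\mathsf U}$ the unipotent radical of $\check\Par_\Theta$. A representation $\rho$ is \emph{$\Theta$-Anosov} if $\alpha(\sigma(\rho(\gamma)))\geq c_0|\gamma|-C$ for some $c_0,C>0$ and all $\alpha\in\Theta$, $\gamma\in\Gamma$. \emph{Projective Anosov} means $\{\alpha_1\}$-Anosov in $\PGL_d$.

We use the following standard facts \cite{Lab,GW12,KLP,BPS}. There are equivariant injective H\"older maps $\xi:\bord\to\G_\R/\Par_\Theta$ and $\check\xi:\bord\to\G_\R/\check\Par_\Theta$. They preserve attracting fixed points, and $\xi(x)$ is transverse to $\check\xi(y)$ for $x\neq y$. The same holds in $\G_\C$ with the complexified parabolic subgroups. The Anosov condition is open, and the boundary maps vary continuously. In a holomorphic family they vary holomorphically, since attracting fixed points do.

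For $\alpha\in\Delta$ there is an irreducible real representation $V$ of $\G$ whose highest restricted weight is a multiple of $\omega_\alpha$ and whose highest weight space is a line $\R v_0$ \cite{Tits}. We call it the Tits representation. It embeds $\G_\R/\Par_\alpha$ in $\P(V)$, and likewise over $\C$. For a suitable norm, the first two singular values of $g\in\G_\R$ on $V$ satisfy $\mathsf s_2/\mathsf s_1=e^{-\alpha(\sigma(g))}$.

By the convergence group theorem \cite{CJ,Gab}, $\Gamma$ has a finite index subgroup isomorphic to a closed orientable surface group. Passing to it changes neither the boundary maps, nor Zariski density, nor whether a cocycle is a coboundary. So we assume that $\Gamma$ is a torsion-free cocompact lattice in $\PSL_2(\R)$. We return to the original group in the last step of Theorem \ref{tB}.

\begin{lemma}\label{l.zariski}
Let $\theta:\Gamma\to\mathsf H$ have Zariski-dense image in a linear algebraic group. Let $I\subsetneq\bord$ be a closed arc or a point, and let $I'$ be a non-degenerate arc. Then $\{\theta(\gamma):\gamma I\subset I'\}$ is Zariski dense in $\mathsf H$. Consequently, if $\zeta$ is an equivariant map from $\bord$ to an $\mathsf H$-variety, the Zariski closure of $\zeta(I')$ contains every orbit $\mathsf H\cdot\zeta(x)$.
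\end{lemma}

\begin{proof}
Choose $\gamma_0$ with attracting point $\gamma_0^+$ in the interior of $I'$ and repelling point $\gamma_0^-\notin I$. For any $\gamma$ we have $\gamma\gamma_0^+\neq\gamma_0^-$, because $\Gamma$ is torsion free. Hence $\gamma_0^n\gamma\gamma_0^nI\subset I'$ for all $n\geq n_0$. The Zariski closure of $\{\theta(\gamma_0^n):n\geq n_0\}$ is a closed semigroup, hence a group, so it contains the identity. Therefore $\theta(\gamma)$ lies in the closure of our set. For the second claim take $I=\{x\}$.
\end{proof}

\subsection{Coding the circle}
For a suitable Fuchsian realization of $\Gamma$, Bowen and Series \cite{BS} construct an eventually expanding map of the circle with a finite Markov partition into arcs, whose branches are elements of $\Gamma$. Replace the map by a power and keep one closed aperiodic class of arcs. This gives a finite directed graph, closed arcs $I_j=[x_j^-,x_j^+]$ indexed by its vertices, and subdivisions
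$$I_j=\bigcup_{e\text{ leaving }j}\gamma_eI_{j(e)},\qquad\gamma_e\in\Gamma,$$
into arcs with disjoint interiors. Here $j(e)$ is the terminal vertex of $e$, the derivative of $\gamma_e$ is at most $1/2$ near $I_{j(e)}$, and there is an edge from each vertex to each vertex. Finitely many translates of the interior of any $I_j$ cover $\bord$.

For a small $\eps_0>0$, let $I_j^+$ be the closed $\eps_0$-neighborhood of $I_j$, let $U_j$ be its open $2\eps_0$-neighborhood, and put $Y_j=\bord\setminus U_j$. Then $\gamma_eI^+_{j(e)}\subset I_j^+$ and $\gamma_e^{-1}Y_j\subset Y_{j(e)}$. Let $Y$ be the disjoint union of the $Y_j$.

A \emph{word} is a path $w=e_1\cdots e_n$ in the graph. We put
$$|w|=n,\qquad\gamma_w=\gamma_{e_1}\cdots\gamma_{e_n},\qquad J_w=\gamma_wI_{j(w)},\qquad J_w^+=\gamma_wI^+_{j(w)},$$
and call $J_w$ a \emph{cylinder}. Sums over words always run over the paths that leave the vertex under consideration. By bounded distortion, $|J_w^+|\leq C|J_w|$. Also $|J_w|$ is bounded above and below by decaying exponentials in $|w|$. For $x\in I_j$, let $w_n(x)$ be the prefix of length $n$ of a path coding $x$; this path is unique outside a countable set. The sequence $\gamma_{w_n(x)}$ is a uniform quasi-geodesic converging to $x$.

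\subsection{Monotone representations}
Fix $\alpha\in\Theta$ with $\dim\mathfrak g_\alpha=1$. Let $E=E_\alpha$ be the sum of the root spaces $\mathfrak g_{-\beta}$ with $\beta\in\alpha+\operatorname{span}(\Delta\setminus\Theta)$. It is an irreducible $\LL$-module, and the analogous spaces for all roots in $\Theta$ generate the Lie algebra $\check{\mathfrak u}$ of $\check{\mathsf U}$ (see \cite{GW25}). Taking the $E$-component of the logarithm defines an $\LL$-equivariant surjective homomorphism $\pi:\check{\mathsf U}\to E$.

Let $\lambda\in E^*$ be a coordinate on $\mathfrak g_{-\alpha}$, extended by zero on the other root spaces. The orbit $\F=\LL\cdot[\lambda]\subset\P(E^*)$ is a real flag manifold of $\LL$. It is connected, spans $E^*$, and is homogeneous under a connected compact subgroup $\mathsf K<\LL$. We fix a $\mathsf K$-invariant Euclidean norm on $E$, and write $\F_\C=\LL_\C\cdot[\lambda]$ for the complexification of $\F$.

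Let $\rho$ be $\Theta$-Anosov and $y\in\bord$. Choose $g\in\G_\R$ with $g\check\Par_\Theta=\check\xi(y)$. For $x\neq y$ there is a unique $u(x)\in\check{\mathsf U}$ with $g^{-1}\xi(x)=u(x)\Par_\Theta$, and we put
$$c(x)=\pi(u(x))\in E.$$
Changing $g$ changes $c$ by an affine map with linear part in $\Ad\LL$.

\begin{defi}\label{d.mono}
The representation $\rho$ is \emph{$\alpha$-monotone} if $\ell\circ c$ is injective on $\bord\setminus\{y\}$ for all $y\in\bord$ and all $[\ell]\in\F$.
\end{defi}

If $\G=\PGL_d$, $\Theta=\{\alpha_1,\alpha_2\}$ and $\alpha=\alpha_1$, then $\dim E=1$ and $c$ is the projection of $\xi^1$ from $\xi^{d-2}(y)$. Monotonicity then says that $(\xi^1(x)\oplus\xi^1(x'))\cap\xi^{d-2}(y)=0$ for distinct $x,x',y$. This is the definition of $(1,1,2)$-hyperconvexity \cite{PSW1}.

We recall what we need about positivity from \cite{GW25,GLW}. If $\G$ has a $\Theta$-positive structure, then for each $\alpha\in\Theta$ we have $\dim\mathfrak g_\alpha=1$, and $E_\alpha$ contains an open acute convex cone invariant under $\LL^\circ$. A $\Theta$-positive representation is $\Theta$-Anosov and its boundary map sends triples of distinct points to positive triples. A triple $(\check\Par_\Theta,\Par_\Theta,u\Par_\Theta)$ is positive when $u$ lies in the interior of the semigroup generated by the exponentials of such cones, one for each root in $\Theta$. In Hermitian groups of tube type the positive representations are the maximal ones, and Zariski-dense maximal representations exist only in tube type \cite{BIW}.

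\begin{lemma}\label{l.positive}
A $\Theta$-positive representation is $\alpha$-monotone for every $\alpha\in\Theta$.
\end{lemma}

\begin{proof}
Given distinct $x,x',y$, choose $g$ so that $u(x)=1$. Since $\pi$ is an open homomorphism, $c(x')-c(x)=\pi(u(x'))$ lies in an open acute invariant cone $\mathcal C\subset E$. Let $h$ be in the open Weyl chamber. For $\mathsf x\in\mathcal C$, the vector $e^{t\alpha(h)}\Ad(\exp th)\mathsf x$ converges, as $t\to+\infty$, to the $\mathfrak g_{-\alpha}$-component of $\mathsf x$. So this component lies in $\overline{\mathcal C}$. As $\mathcal C$ is acute, $\lambda$ does not change sign on $\mathcal C$; as $\mathcal C$ is open, $\lambda$ does not vanish on it. The same holds for every point of $\F=\LL^\circ\cdot[\lambda]$.
\end{proof}

Thus Corollary \ref{cA} follows from Theorem \ref{tA}.

\subsection{Self-affine curves}\label{s.affine}
Let $\rho_z$ be as in Theorem \ref{tA}, with $z$ small. For $y\in Y_j$ choose $g(y,z)\in\G_\C$ sending the standard pair of opposite flags to $(\xi_z(x_j^-),\check\xi_z(y))$. We may take it continuous in $(y,z)$, holomorphic in $z$, and real for real $z$. To do so, first choose a holomorphic lift of $\xi_z(x_j^-)$, then correct it by the unique suitable element of the unipotent radical of $\Par_\Theta$.

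This choice defines curves $c_{y,z}:\bord\setminus\{y\}\to E_\C$ with $c_{y,z}(x_j^-)=0$. Put $b_{y,z}=c_{y,z}(x_j^+)$. For a word $w$ and $y'=\gamma_w^{-1}y$ we have
\begin{equation}\label{e.levi}
g(y,z)^{-1}\rho_z(\gamma_w)\,g(y',z)=u_wl_w\in\check{\mathsf U}_\C\LL_\C,
\end{equation}
where $u_w=u(\gamma_wx^-_{j(w)})$ is bounded. The maps $A_w(y,z)=\Ad(l_w)|_{E_\C}$ form a cocycle, and
\begin{equation}\label{e.affine}
c_{y,z}(\gamma_wx)=c_{y,z}(\gamma_wx^-_{j(w)})+A_w(y,z)\,c_{y',z}(x).
\end{equation}

Let $V$ be the Tits representation of $\alpha$. Under the center of $\LL$, both $\R v_0$ and $Ev_0\cong E$ are weight spaces. Let $\phi_0\in V^*$ be the coordinate on $\R v_0$. For $\ell\in E_\C^*$, let $\tilde\ell$ equal $\ell$ on $Ev_0$ and zero on the other weight spaces. Then
\begin{equation}\label{e.rational}
\ell\circ c_{y,z}=(\tilde\ell/\phi_0)\circ g(y,z)^{-1}\circ\xi_z^\alpha .
\end{equation}
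In particular $\ell\circ c_{y,z}$ is a Lipschitz function on $\xi^\alpha_z(I_j)$.

\begin{lemma}\label{l.size}
For each small $z$, uniformly in $y$ and $w$, the norm $\|A_w(y,z)\|$ decays exponentially in $|w|$, and
$$\diam\xi^\alpha_z(J_w)\lesssim\|A_w(y,z)\|\asymp\frac{\mathsf s_2}{\mathsf s_1}\big(\rho_z(\gamma_w)|V_\C\big).$$
\end{lemma}

\begin{proof}
Put $x=x^-_{j(w)}$. Up to bounded changes of coordinates, $\Ad(l_w)|_{\check{\mathfrak u}_\C}$ is the derivative of $\rho_z(\gamma_w)$ at $\xi_z(x)$. The pairs $(y,\gamma_wx)$ and $(y',x)$ stay in a compact set of pairs of distinct points, and $\gamma_w'(x)\leq2^{-|w|}$. By the dynamical definition of Anosov representations \cite{Lab,GW12}, the derivative of $\rho_z(\gamma_w)$ at $\xi_z(x)$ is exponentially small.

Let $V'=\ker\phi_0$. It is spanned by vectors $\mathsf x_1\cdots\mathsf x_rv_0$ with $r\geq1$, $\mathsf x_i\in\check{\mathfrak u}$ and $\mathsf x_r\in E$, because $E_\beta v_0=0$ for $\beta\in\Theta\setminus\{\alpha\}$. Rescale $l_w$ so that it fixes $v_0$. It then maps such a vector to $(\Ad(l_w)\mathsf x_1)\cdots(\Ad(l_w)\mathsf x_r)v_0$. Hence $\|l_w|_{V'_\C}\|\asymp\|A_w\|\lesssim1$. Both estimates now follow from \eqref{e.levi}.
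\end{proof}

\section{A Markov chain on projections}\label{s.chain}

In Sections \ref{s.chain}--\ref{s.A} we keep the hypotheses of Theorem \ref{tA}, and we omit $z$ from the notation when $z=0$.

\subsection{The chain}
The space of \emph{states} is $\Omega=Y\times\F$, and we put $\Omega_\C=Y\times\F_\C$. For $\omega=(y,[\ell])$ with $y\in Y_j$, define
$$T^z_w\omega=\big(y',[\ell A_w(y,z)]\big),\qquad f^z_\omega=\frac{\ell\circ c_{y,z}}{\ell(b_{y,z})},\qquad p^z_w(\omega)=\frac{\ell\big(A_w(y,z)b_{y',z}\big)}{\ell(b_{y,z})}.$$
By monotonicity, the denominators do not vanish when $\omega$ is near $\Omega$ and $z$ is small. These maps are continuous, and holomorphic in $(\ell,z)$. Their derivatives in $(\ell,z)$ are therefore continuous too.

By \eqref{e.affine}, $p_w^z(\omega)$ is the increment of $f^z_\omega$ along $J_w$. Hence, wherever the terms are defined,
\begin{equation}\label{e.rules}
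\sum_{|w|=n}p^z_w=1,\qquad p^z_{ww'}=p^z_w\cdot p^z_{w'}\circ T^z_w,\qquad f^z_\omega\circ\gamma_w=\text{const}+p^z_w(\omega)f^z_{T^z_w\omega}.
\end{equation}

For $\omega\in\Omega$, the function $f_\omega$ is an increasing homeomorphism from $I_j$ to $[0,1]$. So $m_\omega=df_\omega$ is a probability measure, and $p_w(\omega)=m_\omega(J_w)>0$. By compactness and \eqref{e.rules}, all the $p^t_w$ are positive on $\Omega$ for small real $t$, and
\begin{equation}\label{e.weights}
p^t_w(\omega)\asymp\|\ell A_w(y,t)\|\qquad\text{when }\|\ell\|=1.
\end{equation}
The Markov chain moves from $\omega$ to $T_e\omega$ with probability $p_e(\omega)$. We denote its operator by $\mathcal L\varphi=\sum_ep_e\cdot\varphi\circ T_e$.

Fix a basis $(\ell_i)$ of $E^*$ with $[\ell_i]\in\F$. Then $\|A_w(y)\|\asymp\sum_ip_w(y,[\ell_i])$, so $\sum_{|w|=n}\|A_w\|\asymp1$. Let $\mu$ be arc length on $\xi^\alpha(\bord)$, viewed as a measure on $\bord$. Lemma \ref{l.size} gives $\mu(J_w)\lesssim\sup_n\sum_{|w'|=n}\|A_{ww'}\|\lesssim\|A_w\|$. Together with \eqref{e.rational} this shows that $\mu$ is finite and
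\begin{equation}\label{e.mu}
m_\omega\leq C\mu,\qquad\mu(J_w)\asymp\|A_w\|.
\end{equation}

Let $\hat\xi$ be a local unit lift of $\xi^\alpha$ to $V$, and put $\tau=\hat\xi\wedge d\hat\xi/d\mu\in\Lambda^2V$. The measure class of $\mu$ is $\Gamma$-invariant, and the line $\R\tau(x)$ is equivariant. Differentiating \eqref{e.rational} gives
\begin{equation}\label{e.density}
\frac{dm_\omega}{d\mu}=\frac{|\Pi_\omega(\tau)|}{|\ell(b_y)|\;\phi_0(g(y)^{-1}\hat\xi)^2},\qquad\Pi_\omega=g(y)\cdot(\phi_0\wedge\tilde\ell).
\end{equation}
Thus $m_\omega$ depends continuously on $\omega$ in total variation. Up to scalars, all the $\Pi_\omega$ lie in a single $\G_\R$-orbit.

\subsection{Ergodicity}
The next proof adapts Furstenberg's minimal subspace argument \cite{Fur} to the measure $\mu$, which is not stationary.

\begin{prop}\label{p.equiv}
For every $\omega\in Y_j\times\F$, the measure $m_\omega$ is equivalent to $\mu|_{I_j}$.
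\end{prop}

\begin{proof}
If $\dim E=1$, then $m_\omega(J_w)\asymp\mu(J_w)$ and we are done. So assume that $\rho$ is Zariski dense, and suppose that $\Pi_\omega(\tau)$ vanishes on a set of positive measure.

For a subspace $Z\subset\Lambda^2V$ put $N_Z=\{x\in\bord:\tau(x)\in Z\}$. Choose $Z\subset\ker\Pi_\omega$ minimal with $\mu(N_Z)>0$. By minimality, distinct $\Gamma$-translates $Z',Z''$ of $Z$ satisfy $\mu(N_{Z'}\cap N_{Z''})=0$. Let $\mathcal Z$ be the set of translates $Z'$ such that $m_{\omega'}(N_{Z'})\geq1/2$ for some $\omega'\in\Omega$. By \eqref{e.mu}, $\mathcal Z$ is finite.

Choose a translate $Z_0$ with $\mu(N_{Z_0}\cap I_j)>0$, and let $x$ be a density point of this set along cylinders. Fix $y\in Y_j$ and write $w=w_n(x)$. For each $n$ there is an $i$ with $m_{(y,[\ell_i])}(J_w)\gtrsim\mu(J_w)$. Put $\omega_n=T_w(y,[\ell_i])$ and $Z_n=\rho(\gamma_w)^{-1}Z_0$. By \eqref{e.rules} and \eqref{e.mu}, $m_{\omega_n}(N_{Z_n})\to1$. Along a subsequence, $Z_n$ is a fixed $Z'\in\mathcal Z$ and $\omega_n$ converges to a state $\omega'$ over some vertex $j'$. Then $m_{\omega'}(N_{Z'})=1$.

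If $\gamma\overline{U_{j'}}\subset I_{j'}$, the construction of $T_w$ applies equally to $\gamma$. It produces a state whose measure is the normalized pull-back of $m_{\omega'}$ by $\gamma$. Hence $\rho(\gamma)^{-1}Z'\in\mathcal Z$. By Lemma \ref{l.zariski} the $\G$-orbit of $Z'$ is finite, so $Z'$ is $\G$-invariant. Thus $Z'=Z\subset\ker\Pi_\omega$, and by invariance $Z'\subset\ker\Pi_{\omega'}$. Now \eqref{e.density} gives $m_{\omega'}(N_{Z'})=0$, a contradiction.
\end{proof}

\begin{cor}\label{c.ergodic}
Let $\omega,\omega'\in Y_j\times\F$. For $\mu$-almost every $x\in I_j$, with $w=w_n(x)$ and $n\to\infty$:
\begin{enumerate}
\item $p_w(\omega)/\|A_w\|$ stays bounded away from $0$ and $\infty$;
\item the distance between $T_w\omega$ and $T_w\omega'$ tends to $0$;
\item $\|\Lambda^2A_w\|=o(\|A_w\|^2)$.
\end{enumerate}
Moreover, one probability measure $\nu$ on $\Omega$ is the unique stationary measure of each $\mathcal L^m$. For continuous $\varphi$, the averages $\frac1k\sum_{i<k}\mathcal L^{im}\varphi$ converge uniformly to $\int\varphi\,d\nu$.
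\end{cor}

\begin{proof}
Item (i) follows from martingale convergence and Proposition \ref{p.equiv}.

At a Lebesgue point of $dm_{\omega'}/dm_\omega$ we have $\|m_{T_w\omega}-m_{T_w\omega'}\|\to0$. The $Y$-coordinates of the two states also approach each other, since $\gamma_w\to x\notin Y_j$. So any limit of the pair $(T_w\omega,T_w\omega')$ consists of two states with the same $y$ and the same function $f$. These states coincide, because $c_y$ spans $E$ on every arc. (This is clear if $\dim E=1$, and follows from Lemma \ref{l.zariski} otherwise.) This proves (ii). Applying (ii) to the states $(y,[\ell_i])$ gives (iii).

Every stationary measure of $\mathcal L^m$ charges each $Y_j\times\F$. Given two ergodic ones, choose Birkhoff-typical states $\omega,\omega'$ for them over the same vertex. As $m_\omega$ and $m_{\omega'}$ are equivalent, some $x$ is typical for both and satisfies (ii). So the two measures are equal. Uniform convergence follows from uniqueness, since $\mathcal L$ preserves continuous functions.
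\end{proof}

\subsection{Contraction}
For two states over the same $y$, represented by unit covectors, let $\dd(\omega,\omega')=\|\ell\wedge\ell'\|$. This is a metric on $\F_\C$. Given $\omega\in\Omega$ and $n$, write
$$\|a_w\|_q=\Big(\sum_{|w|=n}p_w(\omega)|a_w|^q\Big)^{1/q}.$$
For $v\in\R^D$ and $X\in\mathsf T_{[\ell]}\F$, we denote by $\partial_{v,X}$ the derivative with respect to $(z,[\ell])$, at $z=0$, in the direction $(v,X)$.

\begin{prop}\label{p.contract}
There are $q\in(2,3]$, $\kappa<1$ and $C$ such that, for all $n$, all $\omega,\omega'\in\Omega$ over the same $y$, and all small real $t$,
\begin{align}
\|\dd(T_w\omega,T^t_w\omega')\|_q&\leq C\big(\kappa^n\dd(\omega,\omega')+|t|\big),\label{e.contract}\\
\|\partial_{v,X}T_w\|_q&\leq C\big(\kappa^n|X|+|v|\big).\label{e.contract'}
\end{align}
\end{prop}

\begin{proof}
Assume $\dim E>1$, since otherwise the left-hand sides vanish. Let $\mathcal Q$ be the closure of the set of points $(y,[\ell],[\ell'],[\ell\wedge\ell'])$ with $[\ell]\neq[\ell']$ in $\F$. This is a compact space on which the $T_w$ act. Over the diagonal, its last coordinate is $[\ell\wedge\dot\ell]$, where $\dot\ell$ is a unit vector orthogonal to $\ell$ and tangent to the cone over $\F$.

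The ratio $r_w=\dd(T_w\omega,T_w\omega')/\dd(\omega,\omega')$ extends to a continuous multiplicative cocycle on $\mathcal Q$. On the diagonal it equals $\|\ell A_w\wedge\dot\ell A_w\|/\|\ell A_w\|^2$. We claim that $\Phi_n=\|r_w\|_2^2$ tends to $0$ at each point of $\mathcal Q$. Off the diagonal, this follows from Corollary \ref{c.ergodic}(ii) and bounded convergence.

On the diagonal, write $\dot\ell=\ell\circ\operatorname{ad}\mathsf k$ with $\mathsf k$ a bounded element of the Lie algebra of $\mathsf K$. By monotonicity and compactness, no element of $\F$ vanishes on a ball of some fixed radius about $b_{y'}$. For $b$ in this ball, the function
$$\varphi(s)=\ell\big(\Ad(\exp s\mathsf k)A_wb\big)$$
therefore has no zero on $\R$, and $|\varphi''|\lesssim\|A_w\|$. Taylor's formula gives Glaeser's inequality $\varphi'(0)^2\leq2|\varphi(0)|\sup|\varphi''|$ \cite{Gla}. Letting $b$ range over the ball, we get
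$$\|\dot\ell A_w\|^2\lesssim\|\ell A_w\|\,\|A_w\|.$$
By \eqref{e.weights} and \eqref{e.mu},
$$p_wr_w^2\lesssim\frac{\|\dot\ell A_w\|^2}{\|\ell A_w\|}\lesssim\mu(J_w).$$
Thus $\Phi_n$ is the $\mu$-integral of the uniformly bounded function $p_wr_w^2/\mu(J_w)$, where $w=w_n(x)$. Since $r_w\leq\|\Lambda^2A_w\|/\|\ell A_w\|^2$, this function tends to $0$ almost everywhere by Corollary \ref{c.ergodic}(i) and (iii). The claim follows.

By compactness there is an $N$ such that at each point of $\mathcal Q$ we have $\Phi_n\leq1/2$ for some $1\leq n\leq N$. Put $M_k=\max\Phi_k$. The identity $\Phi_{n+m}=\sum_{|w|=n}p_wr_w^2\,\Phi_m\circ T_w$ gives $M_k\leq\frac12\max_{1\leq n\leq N}M_{k-n}$ for $k\geq N$. Hence $M_k\to0$.

Choose $n_0$ with $M_{n_0}\leq1/16$. Then choose $q>2$ so close to $2$ that $\|r_w\|_q\leq1/2$ on $\mathcal Q$ for $n=n_0$. For this value of $n$, the triangle inequality gives
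$$\|\dd(T_w\omega,T_w^t\omega')\|_q\leq\tfrac12\dd(\omega,\omega')+C|t|.$$
Iterating with Minkowski's inequality proves \eqref{e.contract}; the last incomplete block changes only the constant. Differentiating \eqref{e.contract} gives \eqref{e.contract'}.
\end{proof}

\section{Pressure forms}\label{s.pressure}

\subsection{Variance and entropy}
For $\omega\in\Omega$ put
$$\V_n(\omega;v,X)=\|\partial_{v,X}\log p_w\|_2^2,\qquad H_n(\omega)=-\sum_{|w|=n}p_w(\omega)\log p_w(\omega).$$
These are the Fisher information and the entropy of the probability vector $(p_w)$. By \eqref{e.rules}, $\partial_{v,X}\log p_w$ has mean zero. So the cross terms cancel in the chain rule, and
\begin{equation}\label{e.chain}
\V_{n+m}(\omega;v,X)=\V_n(\omega;v,X)+\sum_{|w|=n}p_w(\omega)\,\V_m\big(T_w\omega;v,\partial_{v,X}T_w\big).
\end{equation}
Iterating with $m=1$ and using \eqref{e.contract'} gives $\V_n(\omega;v,X)\leq C(n|v|^2+|X|^2)$. Since $\V_n$ is a non-negative quadratic form in $(v,X)$, it follows that
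\begin{equation}\label{e.cross}
|\V_n(\omega;v,X)-\V_n(\omega;v,0)|\leq C\big(\sqrt n\,|v||X|+|X|^2\big).
\end{equation}

\begin{lemma}\label{l.limits}
There are a quadratic form $Q\geq0$ on $\R^D$ and a number $\chi>0$ such that $\V_n(\omega;v,0)/n\to Q(v)$ and $H_n(\omega)/n\to\chi$, uniformly in $\omega\in\Omega$ and $|v|\leq1$.
\end{lemma}

\begin{proof}
We have $H_n=\sum_{i<n}\mathcal L^iH_1$, so Corollary \ref{c.ergodic} applies. The limit is positive by Lemma \ref{l.size} and \eqref{e.weights}.

Write $\V_m$ for the continuous function $\V_m(\,\cdot\,;v,0)$. By \eqref{e.chain}, \eqref{e.cross} and \eqref{e.contract'},
$$\V_{km}=\sum_{i<k}\mathcal L^{im}\V_m+O(k\sqrt m\,|v|^2).$$
Also $\V_n$ increases with $n$. Hence $\limsup_n\max_\Omega\V_n/n$ and $\liminf_n\min_\Omega\V_n/n$ both lie within $O(m^{-1/2}|v|^2)$ of $\frac1m\int\V_m\,d\nu$. Let $m\to\infty$. Uniformity in $v$ is automatic for quadratic forms.
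\end{proof}

We define the pressure form by $\PP^\alpha=Q/\chi$.

\subsection{Dynamical intersection}\label{s.inter}
Let $t$ be real and small. The map $(\omega,x)\mapsto(T_e\omega,\gamma_e^{-1}x)$, where $e=w_1(x)$, preserves the measure $\int m_\omega\,d\nu$. It is ergodic because $\nu$ is the unique stationary measure. Kingman's theorem, Lemma \ref{l.size} and Proposition \ref{p.equiv} show that
$$\chi(t)=\lim_{n\to\infty}\frac1n\,\alpha\big(\sigma(\rho_t(\gamma_{w_n(x)}))\big)=-\lim_{n\to\infty}\frac1n\log\|A_{w_n(x)}(y,t)\|$$
exists for $\mu$-almost every $x$ and does not depend on $x$ or $y$. By Corollary \ref{c.ergodic}(i), $\chi(0)=\chi$. The Morse lemma and the quasi-invariance of $\mu$ then show that the limit \eqref{e.defI} exists almost everywhere on $\bord$, and that
$$\II^\alpha(\rho,\rho_t)=\chi(t)/\chi.$$

When $\rho$ is hyperconvex, \eqref{e.mu} says that $\mu$ is a Gibbs measure for the simple root potential. By Birkhoff's theorem, $\II^{\alpha_1}$ is then the dynamical intersection used in \cite{BPSW}. The next proposition therefore identifies $\PP^{\alpha_1}$ with the form in Theorem \ref{t.bpsw}, the entropy being constant on the real locus.

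\begin{prop}\label{p.inter}
We have $\chi(t)=\chi+\frac12Q(t)+o(|t|^2)$.
\end{prop}

\begin{proof}
For $\omega,\omega'\in\Omega$ over the same $y$, consider the relative entropy
$$K_n(\omega,\omega')=\sum_{|w|=n}p_w(\omega)\log\frac{p_w(\omega)}{p^t_w(\omega')}.$$
Put $\dd=\dd(\omega,\omega')$. When $\dd$ is small, let $X$ be the coordinate of $\omega'$ in a chart centered at $\omega$ with identity differential. Both vectors of weights sum to one, so Taylor expansion gives
$$K_n=\tfrac12\V_n(\omega;t,X)+O_n\big((\dd+|t|)^3\big).$$
In all cases $K_n=O_n(1)$. With \eqref{e.cross}, we obtain for every pair
$$\big|K_n-\tfrac12\V_n(\omega;t,0)\big|\leq C\sqrt n\,(|t|^2+\dd^2)+C_n(|t|^q+\dd^q).$$
Now $K_{kn}(\omega,\omega')=\sum_{i<k}\sum_{|W|=in}p_W(\omega)K_n(T_W\omega,T^t_W\omega')$. So \eqref{e.contract} and Lemma \ref{l.limits} give
\begin{equation}\label{e.KL}
\limsup_{k\to\infty}\,\sup_{\omega'}\Big|\frac{K_{kn}(\omega,\omega')}{kn}-\frac12Q(t)\Big|\leq\eps_n|t|^2+C_n|t|^q,\qquad\text{with }\eps_n\to0.
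\end{equation}

Let $\omega'=(y,[\ell'])$ be distributed according to the $\mathsf K$-invariant probability on $\F$. The manifold $\F$ is connected, analytic, and contained in no hyperplane. By compactness, the probability that $|\ell'(b)|\leq\eps$ tends to $0$ with $\eps$, uniformly over unit vectors $b$. Hence, for $|w|=N$, the quantity $\log\|A_w(y,t)\|-\log p_w^t(\omega')$ is $o(N)$ in probability, uniformly in $w$. It is also always $O(N)$. The average of $K_N(\omega,\omega')/N$ over $\omega'$ therefore tends to $\chi(t)-\chi$. Insert this in \eqref{e.KL}, divide by $|t|^2$, and let $t\to0$ and then $n\to\infty$.
\end{proof}

\subsection{Non-degeneracy}

\begin{prop}\label{p.nondeg}
Assume that $\G$ is simple and $\rho$ is Zariski dense. If $Q(v)=0$, then $\partial_v\rho$ is a coboundary.
\end{prop}

\begin{proof}
Fix $m$. By \eqref{e.chain}, $\V_{km}(\omega;v,0)=o(k)$ is a sum of $k$ expectations of $\V_m(T_W\omega;v,\partial_{v,0}T_W)$. By \eqref{e.contract'} and Chebyshev's inequality, there is then a pair $(\omega_m,X_m)$ with $|X_m|\leq C|v|$ and $\V_m(\omega_m;v,X_m)\leq1/m$. Since $\V_m$ increases with $m$, any limit $(\omega,X)$ of these pairs satisfies $\V_n(\omega;v,X)=0$ for all $n$.

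Thus $\partial_{v,X}f(x)=0$ at the endpoints of all cylinders, and so on the whole arc $I_j$. By \eqref{e.rational}, this equation has the form
\begin{equation}\label{e.tangent}
dF\big(\dot\xi(x)\big)+\dot F\big(\xi(x)\big)=0\qquad(x\in I_j).
\end{equation}
Here $\dot\xi=\partial_v\xi$, the functions $F$ and $\dot F$ are regular on an open cell of $\G/\Par_\Theta$, and $F$ is not constant.

The map $(\xi,\dot\xi):\bord\to\mathsf T(\G/\Par_\Theta)$ is equivariant for $(\rho,\partial_v\rho):\Gamma\to\mathsf T\G=\mathfrak g\rtimes\G$. Let $\mathsf H$ be the Zariski closure of this representation. It surjects onto $\G$, so $\mathsf H\cap\mathfrak g$ is an ideal. If this ideal were $\mathfrak g$, then $\mathsf H=\mathsf T\G$ would act transitively on $\mathsf T(\G/\Par_\Theta)$, and \eqref{e.tangent} would contradict Lemma \ref{l.zariski}. So the ideal is zero, and $\mathsf H$ is the graph of an algebraic cocycle $\G\to\mathfrak g$. Such a cocycle is a coboundary, because $\G$ is semisimple.
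\end{proof}

\section{Proof of Theorem \ref{tA}}\label{s.A}

By Propositions \ref{p.inter} and \ref{p.nondeg}, only the expansion of $\Hff_\alpha$ remains. Fix $\eps\in(0,1)$ and put
$$s_\pm=1+\tfrac12\PP^\alpha(\im z)\pm\eps|z|^2.$$
We show that $s_-\leq\Hff_\alpha(\rho_z)\leq s_+$ for all small $z$.

\subsection{Two drift inequalities}
A \emph{pair} will be an element $(\omega,\omega')\in\Omega\times\Omega_\C$ whose two states lie over the same $y$. For a word $w$ of length $n$, write
$$\dd=\dd(\omega,\omega'),\qquad\dd_w=\dd(T_w\omega,T^z_w\omega'),\qquad p_w=p_w(\omega),\qquad p'_w=p^z_w(\omega').$$
Given $B\geq1$ and $\delta>0$, define
$$\psi(\dd)=\sqrt n\,\dd^2+B(\dd/\delta)^q.$$
The first term absorbs the dependence of the weights on $\omega'$. The second penalizes pairs that leave the region $\dd\leq\delta$.

\begin{lemma}\label{l.drift}
Fix $B$. Take $n$ large, then $\delta$ small, then $z$ small. Every pair with $\dd\leq\delta$ satisfies
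\begin{align}
\sum_{|w|=n}|p'_w|^{s_+}\big(1+\psi(\dd_w)\big)&\leq1+\psi(\dd),\label{e.up}\\
\sum_{|w|=n}|p'_w|^{s_-}\big(1-\psi(\dd_w)\big)&\geq1-\psi(\dd).\label{e.low}
\end{align}
\end{lemma}

\begin{proof}
The constants $C$ below do not depend on $n$ or $\delta$. Put $s=s_\pm$ and $r=\dd+|z|$. Use a holomorphic chart of $\F_\C$ centered at $\omega$, real on $\F$ and with identity differential. In it, $\omega'$ has a coordinate $X\in\mathsf T_\omega\F\otimes\C$ with $|X|=\dd+O(\dd^2)$. Extend $\partial_{v,X}$ complex linearly.

We have $\dd_w=|\partial_{z,X}T_w|+O_n(r^2)$. Applying \eqref{e.contract'} to real and imaginary parts gives
$$\|\dd_w\|_2\leq\|\dd_w\|_q\leq\tfrac14\dd+C|z|.$$
Moreover $|p_w'|^s\leq2p_w$. Therefore
\begin{equation}\label{e.psi}
\sum_w|p'_w|^s\psi(\dd_w)\leq\tfrac14\psi(\dd)+C\sqrt n\,|z|^2+CB\delta^{-q}|z|^q.
\end{equation}
Since $q>2$, the last term is at most $|z|^2$ for small $z$.

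Next write $p_w'=p_w(1+\zeta_w)$, where $\zeta_w=\partial_{z,X}\log p_w+O_n(r^2)$. We have $\sum_wp_w'=1$ and $|1+\zeta|-\operatorname{Re}(1+\zeta)=\frac12(\im\zeta)^2+O(|\zeta|^3)$. Hence
$$\sum_w|p'_w|=1+\tfrac12\V_n(\omega;\im z,\im X)+O_n(r^3).$$
As $s-1=O(|z|^2)$, we also have
$$\sum_w|p'_w|^s=\sum_w|p'_w|-(s-1)H_n(\omega)+O_n(r|z|^2).$$
Using \eqref{e.cross} and $C\sqrt n\,|z|\dd\leq\frac18\sqrt n\,\dd^2+2C^2\sqrt n\,|z|^2$, we obtain
\begin{equation}\label{e.main}
\Big|\sum_w|p'_w|^s-1-\Big(\tfrac12\V_n(\omega;\im z,0)-(s-1)H_n(\omega)\Big)\Big|\leq\tfrac12\psi(\dd)+C\sqrt n\,|z|^2.
\end{equation}
By Lemma \ref{l.limits}, the inner bracket equals $(\mp\eps\chi n+o(n))|z|^2$ for $s=s_\pm$, uniformly in $\omega$. For large $n$ it dominates the terms $C\sqrt n\,|z|^2$ in \eqref{e.psi} and \eqref{e.main}. Both inequalities follow.
\end{proof}

\subsection{The upper bound}
Fix a compact neighborhood $\mathcal N$ of $\Omega$ in $\Omega_\C$ on which, for all small $z$, the representative $\ell'$ normalized by $\ell'(b_{y,z})=1$ has norm $\asymp1$. For $\omega'=(y,[\ell'])\in\mathcal N$ and $N\in n\N$, put
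$$S_N(\omega')=\sum_{|w|=N}\|\ell'A_w(y,z)\|^{s_+}.$$
Expanding $\ell'$ in the basis $(\ell_i)$ gives $S_N(\omega')\leq B\max_iS_N(y,[\ell_i])$, with $B\geq1$ depending only on $\mathcal N$. Apply Lemma \ref{l.drift} with this $B$. Take $\delta$ and $z$ so small that $\omega'$ and $T_w^z\omega'$ lie in $\mathcal N$ whenever $\dd\leq\delta$ and $|w|=n$.

Let $R_N$ be the supremum of $S_N(\omega')/(1+\psi(\dd))$ over pairs with $\dd\leq\delta$. Then $S_N\leq R_N$ on $\Omega$, so $S_N\leq BR_N$ on $\mathcal N$. For a pair with $\dd\leq\delta$ it follows that
$$S_N(T^z_w\omega')\leq\big(1+\psi(\dd_w)\big)R_N.$$
Indeed, this holds by definition if $\dd_w\leq\delta$, and otherwise $\psi(\dd_w)\geq B$.

Since $S_{N+n}(\omega')=\sum_{|w|=n}|p_w'|^{s_+}S_N(T^z_w\omega')$, inequality \eqref{e.up} gives $R_{N+n}\leq R_N$. So $\sum_{|w|=N}\|A_w(y,z)\|^{s_+}$ is bounded. By Lemma \ref{l.size}, $\Hff_\alpha(\rho_z)\leq s_+$.

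\begin{obs}\label{r.exp}
Let $h^\alpha(\rho_z)$ be the critical exponent of $\sum_\gamma(\mathsf s_2/\mathsf s_1)^s(\rho_z(\gamma)|V_\C)$. By the Morse lemma, $\Gamma=F\{\gamma_w\}F$ for a finite set $F$. So Lemma \ref{l.size} and the bound above give $\Hff_\alpha(\rho_z)\leq h^\alpha(\rho_z)\leq s_+$. Thus $h^\alpha$ has the same second order expansion as $\Hff_\alpha$.
\end{obs}

\subsection{The lower bound}
Fix $\omega_0\in Y_j\times\F$ and put $f=f^z_{\omega_0}$. We build a random infinite word from blocks of length $n$, starting at the pair $(\omega_0,\omega_0)$. From a pair $(\omega,\omega')$ with $\psi(\dd)<1$, choose the next block $w$ with probability proportional to
$$|p'_w|^{s_-}\max\big(1-\psi(\dd_w),0\big),$$
and move to $(T_w\omega,T_w^z\omega')$. All pairs visited satisfy $\dd<\delta$. By \eqref{e.low}, the normalizing sum is at least $1-\psi(\dd)>0$. So the probabilities telescope, and a concatenation $W$ of blocks has probability at most $|p^z_W(\omega_0)|^{s_-}$. Call an infinite word \emph{admissible} if all its block prefixes have positive probability. Let $\eta$ be the law of the point of $I_j$ coded by the random word.

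By monotonicity and compactness, if $\delta$ and $z$ are small enough in terms of $n$, there is $c_1>0$ such that
\begin{equation}\label{e.sep}
|f^z_{\omega'}(x)-f^z_{\omega'}(x')|\geq c_1\qquad\text{for }|w|=n,\ x\in J_w,\ x'\in I^+_{j'}\setminus J^+_w,
\end{equation}
whenever $\omega'$ lies over the vertex $j'$ and within $\delta$ of $\Omega$.

Let $r<1$ and let $S\subset\C$ have diameter at most $c_1r$. Consider the admissible words that code points of $f^{-1}(S)$. Cut each at its first block prefix $W$ with $|p^z_W(\omega_0)|\leq r$; such a prefix exists by Lemma \ref{l.size}. Let $\mathcal W$ be the set of these prefixes.

Suppose that $W\in\mathcal W$ comes from the point $x$. We claim that $f^{-1}(S)\cap I_j\subset J_W^+$. If a point $x'$ of this set is not in $J_W^+$, let $W_0$ be the longest block prefix of $W$ with $x'\in J^+_{W_0}$. Then \eqref{e.rules} and \eqref{e.sep} give
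$$|f(x)-f(x')|\geq c_1|p^z_{W_0}(\omega_0)|>c_1r,$$
which is impossible.

The cylinders $J_W$, for $W\in\mathcal W$, have disjoint interiors. By the claim, they all meet the enlargement of the shortest one. Since $|J^+_W|\leq C|J_W|$, there are boundedly many of them. Hence $\eta(f^{-1}(S))\leq Cr^{s_-}$, and the mass distribution principle shows that $f(I_j)$ has dimension at least $s_-$. By \eqref{e.rational}, $f(I_j)$ is a Lipschitz image of $\xi_z^\alpha(I_j)$. So $\Hff_\alpha(\rho_z)\geq s_-$, and Theorem \ref{tA} is proved.\qed

\section{Proof of Theorem \ref{tB}}\label{s.B}

\subsection{Folds increase the dimension}
Let $\rho:\Gamma\to\PGL(V)$ be irreducible and projective Anosov, with $V$ real or complex. Write $\xi$ for its boundary map to $\P(V)$, and $\phi_y\in V^*$ for an equation of the hyperplane $\check\xi(y)$. By Lemma \ref{l.zariski}, the image of every arc spans $V$.

A \emph{projection} is a non-constant function $(\ell/\phi_y)\circ\xi$ on some $I_j$, with $y\in Y_j$ and $\ell\in V^*$. It is constant on no subarc. Let $\mathcal B$ be the set of projections $f$ with $f(x_j^-)=0$ and $\diam f(I_j)=1$. Since $\xi(I_j)$ spans $V$, the set $\mathcal B$ is compact for the uniform norm. If $f$ is a projection, then so is $f\circ\gamma_w$, and it can be normalized to lie in $\mathcal B$.

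The following proposition is the main step. A different use of density points to obtain monotonicity, for $d=3$, appears in \cite{Yao}.

\begin{prop}\label{p.fold}
If $V$ is real and $\xi(\bord)$ has Hausdorff dimension one, then some projection is monotone.
\end{prop}

\begin{proof}
Suppose that none is. By compactness there is $\theta>0$ such that each $f\in\mathcal B$ takes every value in some interval of length $\theta$ at least twice. We show that the dimension exceeds one.

\emph{Step 1: almost every value of $f\in\mathcal B$ is taken infinitely often.} Otherwise there is a cylinder $J$ such that the set $S$ of values taken exactly once on $J$ has positive measure. Let $f(x)$, with $x\in J$, be a density point of $S$. For large $n$ the cylinders $J_{w_n(x)}$ may be taken inside $J$. Their images are non-degenerate intervals shrinking to $f(x)$. A proportion $\theta$ of each lies outside $S$, which is a contradiction.

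\emph{Step 2: selecting cylinders.} Fix a large even integer $M$. For $f\in\mathcal B$, consider the set of values that belong to $f(J_w)$ for at least $M$ words of length $n$. Its measure is continuous in $f$ and non-decreasing in $n$, and tends to $1$ by Step 1. By compactness we can fix $n$ so that it exceeds $1/2$ for all $f\in\mathcal B$.

A finite family of closed intervals has a subfamily with the same union and multiplicity at most two. Remove such a subfamily from $\{f(J_w)\}_{|w|=n}$, and repeat on what remains, $M/2$ times in all. Each round covers the set of values above. The removed words form a family $\mathcal W(f)$ such that
\begin{equation}\label{e.select}
\sum_{w\in\mathcal W(f)}\mathbf 1_{f(J_w)}\leq M,\qquad\sum_{w\in\mathcal W(f)}|f(J_w)|\geq M/4.
\end{equation}

\emph{Step 3: a Frostman measure.} Fix $f\in\mathcal B$. Choose $w\in\mathcal W(f)$ with probability proportional to $|f(J_w)|$. Replace $f$ by the normalization of $f\circ\gamma_w$, and iterate. Let $\eta$ be the law of the resulting point. By \eqref{e.select}, a concatenation $W$ of $k$ selected blocks has probability at most $(4/M)^k|f(J_W)|$.

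Both $\xi$ and $\xi^{-1}$ are H\"older. For $\xi^{-1}$, note that two points of $\bord$ at distance $r$ can be moved a definite distance apart by an element of length $O(1+|\log r|)$, and that the generators act on $\P(V)$ by Lipschitz maps. So there are constants $0<c_1<c_2$, independent of $M$ and $n$, with the following properties. Let $S\subset\P(V)$ have diameter at most $r$, with $r$ small, and put
$$k=\lfloor c_1|\log r|/n\rfloor,\qquad k'=\lceil c_2|\log r|/n\rceil.$$
Then $\xi^{-1}(S)$ meets at most two cylinders of length $kn$, and $|f(J_W)|\leq r$ when $|W|=k'n$.

The set $f(\xi^{-1}(S))$ lies in an interval of length $Cr$. The selected words of length $k'n$ that extend a given word of length $kn$ have images of multiplicity at most $M^{k'-k}$. Therefore
$$\eta(\xi^{-1}(S))\leq2\,(4/M)^{k'}M^{k'-k}(C+2)\,r\leq C_M\,r^{1+(c_1\log M-c_2\log4)/n}.$$
For large $M$ the exponent exceeds one, and the mass distribution principle concludes the proof.
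\end{proof}

\subsection{The limit curve is Lipschitz}\label{s.lip}
Let $\rho$ be as in Theorem \ref{tB}, put $V=\C^d$, and assume that the limit curve $\Lambda$ has dimension one. The converse implication in the theorem is immediate.

Irreducibility passes to finite index subgroups. Indeed, a non-zero subspace invariant under such a subgroup is not contained in all the hyperplanes $\check\xi(y)$. So it contains an attracting fixed point, and hence all of $\Lambda$. We may therefore assume that $\Gamma$ is a surface group and that the Zariski closure $\G$ of $\rho(\Gamma)$, in $\PGL_d(\C)$ viewed as a real group, is connected.

No arc of $\Lambda$ lies in a hyperplane. By Baire's theorem $\Lambda$ is not contained in finitely many hyperplanes, so it contains a projective frame. The center of $\G$ fixes $\Lambda$ pointwise and is thus trivial. Since $\G$ acts irreducibly, it is reductive, hence semisimple and adjoint.

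Let $\sum n_i\varpi_i$ be the highest weight of the irreducible $\mathfrak g_\C$-module $V$. Here the $\varpi_i$ are the fundamental weights of $\mathfrak g_\C$, for an order compatible with the restricted roots. By proximality, the highest restricted weight space is a complex line $\C v$. So the simple roots with $n_i>0$ have non-zero restrictions; let $\Theta$ be the set of these restrictions. On $V$ we have $\log(\mathsf s_1/\mathsf s_2)=\min_{\alpha\in\Theta}\alpha\circ\sigma$, so $\rho$ is $\Theta$-Anosov in $\G_\R$. The orbit of $[v]$ is an embedded copy of $\G_\R/\Par_\Theta$, in which $\Lambda$ is the limit curve (compare \cite[\S4]{GW12}).

Let $\alpha\in\Theta$. The curve $\xi^\alpha(\bord)$ is a smooth image of $\Lambda$, so it has dimension one. Apply Proposition \ref{p.fold} to the Tits representation of $\alpha$. We obtain a non-constant rational function $F$ on $\G/\Par_\alpha$ that is regular and monotone along some $\xi^\alpha(I_j)$.

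Fix $x\in\bord$. If $\gamma x$ is interior to $I_j$, then $F\circ\rho(\gamma)$ is monotone along $\xi^\alpha$ near $x$. We claim that the differentials of these functions span the cotangent space at $\xi^\alpha(x)$. Let $\mathfrak h\subset\mathfrak g$ be the set of elements whose tangent vector at $\xi^\alpha(x)$ is killed by all of them. By Lemma \ref{l.zariski}, $\mathfrak h$ consists of the left-invariant vector fields that annihilate the rational function $g\mapsto F(g\,\xi^\alpha(x))$. So $\mathfrak h$ is a proper subalgebra containing the stabilizer of $\xi^\alpha(x)$. This stabilizer is a maximal subalgebra, so the two are equal. This proves the claim.

The manifold $\G_\R/\Par_\Theta$ embeds in $\prod_{\alpha\in\Theta}\G_\R/\Par_\alpha$. So near $\xi(x)$ it has smooth coordinates $h_1,\dots,h_N$ that, after sign changes, are all non-decreasing along $\Lambda$. The increment of each $h_i$ along an arc is then at most the increment of $\sum_ih_i$. Hence $\Lambda$ is locally a Lipschitz graph over $\sum_ih_i$.

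\subsection{The representation is real}
Fix $i$ with $n_i>0$, and let $V_i$ be the fundamental module of highest weight $\varpi_i$, with highest weight vector $v_i$. It gives an irreducible projective Anosov representation into $\PGL(V_i)$. The limit curve of this representation is a smooth image of $\Lambda$, so it is rectifiable.

Choose a point $x$ interior to some $I_j$ at which the arc length parametrization of this curve has non-zero derivative. Choose a complex projection $f$ whose derivative there is $1$. On $J_{w_n(x)}$ we have
$$\im\big(f-f(x)\big)=o\big(\diam f(J_{w_n(x)})\big).$$
So the normalizations of $f\circ\gamma_{w_n(x)}$ accumulate on a real-valued element of $\mathcal B$. Thus there are linearly independent $\ell,\phi\in V_i^*$ such that $\ell/\phi$ is real along an arc of the limit curve. By Lemma \ref{l.zariski}, $\im(\ell\bar\phi)$ vanishes on the whole orbit $\G_\R\cdot[v_i]$.

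Let $\widetilde G$ be the simply connected complex group with Lie algebra $\mathfrak g_\C$, and let $G'<\widetilde G$ be the connected real subgroup with Lie algebra $\mathfrak g$. For a regular function $\Psi$ on $\widetilde G$, let $\overline\Psi$ be the regular function that is the complex conjugate of $\Psi$ on $G'$. Put $\Psi(g)=\ell(gv_i)$ and $\Phi_i(g)=\phi(gv_i)$. We have shown that
$$\Psi\,\overline{\Phi_i}=\overline\Psi\,\Phi_i.$$

The ring $\C[\widetilde G]$ is a unique factorization domain whose units are the non-zero constants \cite{Pop}. By the algebraic Peter--Weyl theorem, the functions that are right semi-invariant under the Borel subgroup, with weight $\varpi$, are the matrix coefficients of a highest weight vector of weight $\varpi$. In particular $\varpi$ is dominant, and it is zero only for constants. The Borel subgroup is connected, so the irreducible factors of such a function are again semi-invariant. Since $\varpi_i$ is not a sum of two non-zero dominant weights, $\Psi$ and $\Phi_i$ are irreducible, and so are their conjugates.

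As $\Psi$ and $\Phi_i$ are not proportional, $\overline{\Phi_i}$ must be a multiple of $\Phi_i$. After rescaling, $\Phi_i$ is real on $G'$. The product $\prod_i\Phi_i^{n_i}$ is then real on $G'$, and it equals $g\mapsto\ell_0(gv)$ for some non-zero $\ell_0\in V^*$. By irreducibility, the $G'$-translates of $\ell_0$ contain a basis of $V^*$. In these coordinates $\Lambda\subset G'\cdot[v]\subset\P(\R^d)$.

Finally, each element of the original group preserves $\Lambda$. So it sends a real projective frame to a real projective frame, and belongs to $\PGL_d(\R)$. This proves Theorem \ref{tB}.\qed

\subsection{Proof of Corollary \ref{cB}}
Real hyperconvex representations have a $C^1$ limit curve \cite{PSW1}, which gives one implication. Conversely, assume $\Hff_{\alpha_1}(\rho)=1$. By Theorem \ref{tB} we may take $\rho$ real.

Let $\gamma$ have infinite order and put $y=\gamma^-$. Take the coordinates $h_i$ of Section \ref{s.lip} at $\xi(\gamma^+)$. Any smooth function whose differential there is close to that of $\sum_ih_i$ is monotone along $\Lambda$ near this point. So $(\ell/\phi_y)\circ\xi$ is monotone near $\gamma^+$ for all $\ell$ in a non-empty open subset of $(\R^d)^*$.

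The first two eigenvalues of $\rho(\gamma)$ are real, and each is the only one of its modulus. Choose $\ell$ in the open set above that does not vanish on the second eigenline. After affine normalization, $(\ell/\phi_y)\circ\xi\circ\gamma^n$ converges on $\bord\setminus\{y\}$, locally uniformly, to the projection $c$ from $\xi^{d-2}(y)$. Hence $c$ is monotone for a dense set of $y$, and so for all $y$ by continuity. By irreducibility $c$ is constant on no arc, so it is injective. This is $(1,1,2)$-hyperconvexity.\qed

\end{document}
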